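\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\AS}{{\mathcal A}_{\mathcal S}}
\let \a=\alpha
\let \d=\delta
\let \s=\sigma
\let \O=\Omega

\begin{document}
\title[A dimension-free $A_2$ theorem]
{A dimension-free $A_2$ theorem for the Riesz and Beurling--Ahlfors transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an $A_2$ theorem with an absolute constant for the vector Riesz transform, the Beurling--Ahlfors transform on
differential forms, and all matrix valued Riesz transforms of order one or two. The bound is linear in the heat $A_2$
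characteristic and polynomial in the classical one. We also show that the $L^p$ norm of the Beurling--Ahlfors transform is comparable to
$\max(p,p')-1$ uniformly in the dimension. This is the Iwaniec--Martin conjecture up to an absolute factor.
\end{abstract}

\maketitle

\section{Introduction}

Let $1<p<\infty$, let $w$ be a weight on $\R^n$, and put $\s=w^{1-p'}$. The classical and the heat $A_p$ characteristics of $w$ are
$$\|w\|_{A_p}=\sup_{B}\langle w\rangle_B\langle\s\rangle_B^{p-1},\qquad
\|w\|_{A_p^h}=\sup_{x\in\R^n,\,t>0}e^{t\Delta}w(x)\big(e^{t\Delta}\s(x)\big)^{p-1},$$
where $\langle w\rangle_B$ is the mean of $w$ over a Euclidean ball $B$. They are comparable, with constants depending on $n$ and $p$.
The $A_2$ theorem of T.~Hyt\"onen \cite{H1} bounds a Calder\'on--Zygmund operator $T$ on $L^2(w)$ by $c(n,T)\|w\|_{A_2}$.
Our aim is to remove the dependence on $n$ for the classical singular integrals.

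Let $H_1,H_2$ be finite dimensional Hilbert spaces. Let $P$ be a homogeneous polynomial on $\R^n$ of degree one or two, whose
coefficients are linear maps from $H_1$ to $H_2$. We call the operator
$$\widehat{Tf}(\xi)=P(\xi/|\xi|)\widehat f(\xi)$$
a {\it Riesz operator}. Its unweighted norm is $\|T\|_{L^2}=\max_{|\xi|=1}\|P(\xi)\|$. This norm equals one for the vector Riesz transform
$R=(R_1,\dots,R_n)$, for the matrix $(R_lR_{l'})$ with the Hilbert--Schmidt norm, for the Hodge projections, and for the Beurling--Ahlfors transform on differential forms,
$$S=(dd^*-d^*d)(dd^*+d^*d)^{-1}.$$

\begin{theorem}\label{weighted} Let $1<p<\infty$. There is a constant $C_p$, depending only on $p$, such that for every $n$, every Riesz operator $T$ on $\R^n$
and every $w\in A_p$,
\begin{equation}\label{lin}
\|T\|_{L^p(w)}\le C_p\|T\|_{L^2}\|w\|_{A_p^h}^{\max(1,\frac1{p-1})}
\end{equation}
and
\begin{equation}\label{comp}
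\|w\|_{A_p^h}\le \big(2\|w\|_{A_p}\big)^{C_p}.
\end{equation}
\end{theorem}

In each fixed dimension, (\ref{lin}) is the usual $A_p$ bound with its optimal exponent. Together with (\ref{comp}), it shows that
the norms of $R$ and $S$ on $L^p(w)$ are controlled by $p$ and $\|w\|_{A_p}$ alone. Without a weight we obtain the optimal order in $p$.
Write $p^*=\max(p,p')$.

\begin{theorem}\label{unweighted} There is an absolute constant $C$ such that, for every Riesz operator $T$ and every $1<p<\infty$,
$$\|T\|_{L^p}\le C(p^*-1)\|T\|_{L^2}.$$
In particular, $\|S\|_{L^p}\le C(p^*-1)$ in all dimensions.
\end{theorem}

The theorem also gives, for smooth compactly supported functions $u$ and forms $\omega$,
$$\|\nabla^2u\|_{L^p}\le C(p^*-1)\|\Delta u\|_{L^p},\qquad \|\nabla\omega\|_{L^p}\le C(p^*-1)\|(d+d^*)\omega\|_{L^p}.$$

The closest earlier dimension-free estimates concern:

\begin{list}{\labelitemi}{\leftmargin=1em}
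\item $R$ on $L^p$ (E. Stein \cite{St2}, 1983), with a bound of order $p^*-1$ (R.~Ba\~nuelos and G. Wang \cite{BW}, 1995);
\item second order Riesz transforms with scalar coefficients, for which the heat flow method of S. Petermichl and A. Volberg \cite{PV} (2002) gives (\ref{lin}) with $p=2$;
\item $R$ on $L^2(w)$, with a bound linear in the Poisson $A_2$ characteristic (K.~Domelevo, S. Petermichl and J. Wittwer \cite{DPW}, 2017; see also \cite{DPS});
\item self-improvement of the heat $A_p$ condition (L. Slavin and P. Zatitskii \cite{SZ}, 2021).
\end{list}

For $n\ge2$ the Poisson characteristic is infinite for many $A_2$ weights, such as $|x|^a$ with $1\le a<n$. We know of no earlier dimension-free
bound for $R$ that covers all of $A_2$.

The operator $S$ was introduced into the theory of quasiregular mappings by T. Iwaniec and G. Martin \cite{IM}. Its $L^p$ norms govern the
exponents in their regularity and removability theorems. They conjectured that, for all $n\ge2$, the norm $\|S\|_{L^p}$ equals its known lower bound $p^*-1$.
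The following upper bounds all grow linearly with $n$:

\begin{list}{\labelitemi}{\leftmargin=1em}
\item the original estimate (T. Iwaniec and G. Martin \cite{IM}, 1993);
\item a martingale estimate (R. Ba\~nuelos and A. Lindeman \cite{BL}, 1997);
\item a Bellman function estimate (S. Petermichl, L. Slavin and B. Wick \cite{PSW}, 2011);
\item the bound $(\frac n2+1)(p^*-1)$ (T. Hyt\"onen \cite{H2}, 2011).
\end{list}

Recently Y. Ouyang, D. Spector and C. Stockdale \cite{OSS} obtained a dimension-free weak type $(1,1)$ bound for $R$ from an obstacle problem.
Their method may offer another route to the unweighted Theorem~\ref{unweighted}. It is not used here.

A. Lerner \cite{L} derived the $A_2$ theorem from a domination of $T$ by positive sparse operators, valid in every Banach function space.
Our main step is a domination of this kind with an absolute constant. For bounded compactly supported $f$ and $g$ we prove that
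\begin{equation}\label{dom}
\Big|\int_{\R^n}\langle Tf,g\rangle\,dx\Big|\le C\|T\|_{L^2}\sup_{\mathcal S}\int_{\R^n}(\AS|f|)\,|g|\,dx .
\end{equation}
Here $\AS$ is a positive operator built from Gaussian averages along a sparse sequence ${\mathcal S}$ of stopping times (see Section 2).
By duality, (\ref{dom}) implies
$$\|Tf\|_X\le C\|T\|_{L^2}\sup_{\mathcal S}\big\|\AS|f|\big\|_X$$
for every Banach function space $X$. The weighted bounds for $\AS$ are elementary, so (\ref{lin}) and Theorem \ref{unweighted} follow at once.

Let us explain why the dimension disappears. Suppose that $P(\xi)=\sum A_{ll'}\xi_l\xi_{l'}$, and let $u,v$ be the heat extensions of $f,g$.
Martingale and Bellman function proofs estimate $\sum\langle A_{ll'}\partial_lu,\partial_{l'}v\rangle$ pointwise. This costs the norm of the block matrix
$(A_{ll'})$, which for $S$ is of order $n$. Plancherel's theorem costs only $\max\|P\|$, but it applies only to integrals over all of $\R^n$.
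We therefore cut $u$ and $v$ smoothly along the level sets of the heat extensions of $|f|$ and $|g|$, and apply Plancherel's theorem to each piece.
The cutoffs are scalar, so the errors again involve only the symbol $P$. The underlying identity is the IMS localization formula from the
theory of Schr\"odinger operators \cite[Ch.~3]{CFKS}.

Two questions remain open. We do not obtain the conjectured constant $C=1$ for $S$. We also do not know whether (\ref{lin}) holds with $\|w\|_{A_p}$ in place
of $\|w\|_{A_p^h}$. On the other hand, the restriction on the degree of $P$ is necessary; see Remark \ref{three}.

\section{Preliminaries}

The letters $c,C$ denote positive absolute constants, and $C_p$ denotes constants depending only on $p$. They may change from line to line.
For a vector valued function $u$ we write $|\nabla u|^2=\sum_l|\partial_lu|^2$. The Fourier transform is unitary, and $\widehat{\partial_lf}=i\xi_l\widehat f$.

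\subsection{Sparse sequences}

Let $(Y_s)$ be the Brownian motion in $\R^n$ with generator $\Delta$. Let $({\mathcal F}_s)$ be its filtration, and $\PP_x$ its law when $Y_0=x$.
Put $\E=\int_{\R^n}\E_x\,dx$. Since Lebesgue measure is invariant,
\begin{equation}\label{inv}
\E\, f(Y_s)=\int_{\R^n}f\,dx\qquad(f\ge0,\ s\ge0).
\end{equation}
Given $t_0>0$ and $f\ge0$, we use the martingale
$$f_s=\big(e^{(t_0-s)\Delta}f\big)(Y_s)=\E_x\big(f(Y_{t_0})\,|\,{\mathcal F}_s\big),\qquad 0\le s\le t_0.$$

A {\it sparse sequence} ${\mathcal S}$ consists of a number $t_0>0$ and stopping times $0=\tau_0\le\tau_1\le\dots\le t_0$ such that
$$\PP_x(\tau_{m+1}<t_0\,|\,{\mathcal F}_{\tau_m})\le 1/2\qquad(x\in\R^n,\ m\ge0).$$
The sets $E_m=\{\tau_m<t_0=\tau_{m+1}\}$ are pairwise disjoint. On $\{\tau_m<t_0\}$, the conditional probability of $E_m$ given ${\mathcal F}_{\tau_m}$ is at least $1/2$.
Define
$$\AS f(y)=\E\Big(\sum_m{\bf 1}_{\{\tau_m<t_0\}}f_{\tau_m}\,\Big|\,Y_{t_0}=y\Big).$$
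By (\ref{inv}) and optional stopping,
\begin{equation}\label{form}
\int_{\R^n}(\AS f)g\,dx=\E\sum_m{\bf 1}_{\{\tau_m<t_0\}}f_{\tau_m}g_{\tau_m}\qquad(f,g\ge0).
\end{equation}

Sparse domination of martingales is due to M. Lacey \cite{La} in discrete time; for continuous time see \cite{DPS}.
The next proposition is a standard argument, which goes back to \cite{CMP} for $p=2$ and to \cite{M} for general $p$. We include it to exhibit the constants.

\begin{prop}\label{sparse} For every sparse sequence,
$$\|\AS\|_{L^p}\le 2pp'\qquad\text{and}\qquad \|\AS\|_{L^p(w)}\le C_p\|w\|_{A_p^h}^{\max(1,\frac1{p-1})}.$$
\end{prop}

\begin{proof} The right side of (\ref{form}) is at most
$$2\,\E\sum_m{\bf 1}_{E_m}f_{\tau_m}g_{\tau_m}\le 2\,\E\big(\sup_mf_{\tau_m}\sup_mg_{\tau_m}\big).$$
The first bound follows from the inequalities of H\"older and Doob, and (\ref{inv}).

The form (\ref{form}) is symmetric, and $\|\s\|_{A_{p'}^h}=\|w\|_{A_p^h}^{1/(p-1)}$. Hence it suffices to prove the second bound for $p\ge2$.
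On $\{\tau_m<t_0\}$ put
$$a_m=\E_x\big({\bf 1}_{E_m}\s(Y_{t_0})\,|\,{\mathcal F}_{\tau_m}\big),\qquad b_m=\E_x\big({\bf 1}_{E_m}w(Y_{t_0})\,|\,{\mathcal F}_{\tau_m}\big).$$
Since $w^{1/p}\s^{1/p'}=1$, H\"older's inequality gives $z_m:=b_m^{1/p}a_m^{1/p'}\ge1/2$. Using $\s_{\tau_m}\ge a_m$ and $p\ge2$, we obtain
$$\frac{w_{\tau_m}\s_{\tau_m}}{a_m^{1/p}b_m^{1/p'}}=\frac{w_{\tau_m}}{b_m}\,\frac{\s_{\tau_m}}{a_m}\,z_m
\le\frac{w_{\tau_m}}{b_m}\Big(\frac{\s_{\tau_m}}{a_m}\Big)^{p-1}z_m=\frac{w_{\tau_m}\s_{\tau_m}^{p-1}}{z_m^{p-1}}\le 2^{p-1}\|w\|_{A_p^h}.$$
Let $\phi_m=f_{\tau_m}/\s_{\tau_m}$ and $\psi_m=g_{\tau_m}/w_{\tau_m}$. By H\"older's inequality, (\ref{form}) is at most
$$2^{p-1}\|w\|_{A_p^h}\Big(\E\sum_m{\bf 1}_{E_m}\phi_m^p\,\s(Y_{t_0})\Big)^{1/p}\Big(\E\sum_m{\bf 1}_{E_m}\psi_m^{p'}w(Y_{t_0})\Big)^{1/p'}.$$
Now $\phi_m$ is the conditional expectation of $(f/\s)(Y_{t_0})$ with respect to the finite measure $\s(Y_{t_0})\,d\PP_x$.
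Apply Doob's inequality for this measure, integrate in $x$, and use (\ref{inv}). This bounds the first bracket, with its exponent, by $p'\|f\|_{L^p(w)}$.
In the same way the second is bounded by $p\|g\|_{L^{p'}(\s)}$.
\end{proof}

\subsection{Averages of weights}

For a probability measure $\mu$ on $\R^n$ write
$$[w]_\mu=\Big(\int w\,d\mu\Big)\Big(\int\s\,d\mu\Big)^{p-1}.$$
By H\"older's inequality, $[w]_\mu\ge1$. Let $\beta_r$ be the normalized Lebesgue measure on the ball $B_r=B(0,r)$, and let
$$d\gamma(y)=(n/2\pi)^{n/2}e^{-n|y|^2/2}\,dy.$$
The quantity $\|w\|_{A_p}$ is invariant under translations and dilations. Therefore, to bound $\|w\|_{A_p^h}$ in terms of $\|w\|_{A_p}$, it is enough to bound $[w]_\gamma$.

The following comparison is well known (cf. \cite{PV}). We need its dependence on $n$.

\begin{prop}\label{crude} We have $[w]_\gamma\le C_p^n\|w\|_{A_p}$.
\end{prop}

\begin{proof} Note that $(n/2\pi)^{n/2}|B_1|\le e^{n/2}$ and $(j-1)^2\ge j^2/2-1$. So for $j\ge1$ the density of $\gamma$ on $B_j\setminus B_{j-1}$ is at most $e^{n-nj^2/4}/|B_1|$. Hence
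$$\int w\,d\gamma\le Ce^n\sup_{j\ge1}e^{-nj^2/8}\frac{w(B_j)}{|B_1|},$$
and the same holds for $\s$. If $m=\max(j,k)$, then $w(B_j)\s(B_k)^{p-1}\le \|w\|_{A_p}m^{np}|B_1|^p$. It remains to observe that
$m^pe^{-\min(1,p-1)m^2/8}\le C_p$.
\end{proof}

\begin{prop}\label{conv} For every $r>0$ we have $[w]_{\beta_r*\beta_r}\le\|w\|_{A_p}^2$.
\end{prop}

\begin{proof} Let $Q=\|w\|_{A_p}$, $q=1/(p-1)$ and $\beta=\beta_r$. Put $a(x)=\int w(x+y)\,d\beta(y)$. The $A_p$ condition in the variable $y$ gives
$$\Big(\int\s\,d(\beta*\beta)\Big)^{p-1}\le Q\Big(\int a^{-q}\,d\beta\Big)^{1/q}.$$
By the reverse Minkowski inequality for the negative exponent $-q$, and the $A_p$ condition in the variable $x$,
$$\Big(\int a^{-q}d\beta\Big)^{-1/q}\ge\int\Big(\int w(x+y)^{-q}d\beta(x)\Big)^{-1/q}d\beta(y)\ge\frac1Q\int w\,d(\beta*\beta).$$
These two inequalities prove the proposition.
\end{proof}

\section{Proof of (\ref{dom})}

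Assume that $\|T\|_{L^2}=1$, and that neither $f$ nor $g$ vanishes almost everywhere. Set
$$u=e^{t\Delta}f,\qquad v=e^{t\Delta}g,\qquad F=e^{t\Delta}|f|,\qquad G=e^{t\Delta}|g|.$$
These functions are smooth on $\R^n\times(0,\infty)$. Moreover $F,G>0$, $|u|\le F$ and $|v|\le G$. Define
$$\rho=\frac{|\nabla u|^2+|\nabla F|^2}{F^2}+\frac{|\nabla v|^2+|\nabla G|^2}{G^2},\qquad
{\mathcal E}=\int_0^\infty\!\!\int_{\R^n}FG\rho\,dx\,dt.$$
We split (\ref{dom}) into the two estimates
\begin{equation}\label{in1}
\Big|\int_{\R^n}\langle Tf,g\rangle\,dx\Big|\le C{\mathcal E}
\end{equation}
and
\begin{equation}\label{in2}
{\mathcal E}\le 72\sup_{\mathcal S}\int_{\R^n}(\AS|f|)\,|g|\,dx.
\end{equation}

We begin with (\ref{in1}), where we may assume that ${\mathcal E}<\infty$. Fix a real function $\varphi\in C_c^\infty(-1,1)$ with $\sum_{j\in{\mathbb Z}}\varphi(s-j)^2=1$ for all $s\in\R$.
For $\a=(j,k)\in{\mathbb Z}^2$ put
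$$\chi_\a=\varphi(\log F-j)\,\varphi(\log G-k),\qquad U_\a=e^{-j}\chi_\a u,\qquad V_\a=e^{-k}\chi_\a v.$$
Then
\begin{equation}\label{part}
\sum_\a\chi_\a^2=1\qquad\text{and}\qquad\sum_\a\chi_\a\nabla\chi_\a=0.
\end{equation}
Further, put
$$\O_\a=\{|\log F-j|<1,\ |\log G-k|<1\},\quad \lambda_\a=e^{j+k},\quad {\mathcal E}_\a=\iint_{\O_\a}\rho\,dx\,dt.$$
Each point lies in at most four of the sets $\O_\a$, and $\lambda_\a\le e^2FG$ on $\O_\a$. Hence
\begin{equation}\label{sum}
\sum_\a\lambda_\a{\mathcal E}_\a\le 4e^2{\mathcal E}.
\end{equation}
If $t$ stays in a compact subinterval of $(0,\infty)$, then $F(x,t)\to0$ uniformly as $|x|\to\infty$. So for such $t$ the smooth functions $U_\a(t)=U_\a(\cdot,t)$ and $V_\a(t)=V_\a(\cdot,t)$ are supported in a fixed compact set.

\begin{lemma}\label{pieces} Let $U$ be either $U_\a$ or $V_\a$. Then $|U|\le e$, and
$$|\nabla\chi_\a|^2+|\nabla U|^2+|(\partial_t-\Delta)U|\le C\rho\,{\bf 1}_{\O_\a}.$$
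\end{lemma}

\begin{proof} Since $F$ solves the heat equation, $(\partial_t-\Delta)\log F=|\nabla\log F|^2$, and similarly for $G$. The chain rule therefore gives
$$|\nabla\chi_\a|^2+|(\partial_t-\Delta)\chi_\a|\le C\big(|\nabla\log F|^2+|\nabla\log G|^2\big){\bf 1}_{\O_\a}\le C\rho\,{\bf 1}_{\O_\a}.$$
On $\O_\a$ we have $e^{-j}|u|\le e$ and $e^{-j}|\nabla u|\le e\rho^{1/2}$. The bounds for $U_\a$ now follow from the Cauchy--Schwarz inequality and the identities
\begin{align*}
\partial_lU_\a&=e^{-j}\big((\partial_l\chi_\a)u+\chi_\a\partial_lu\big),\\
(\partial_t-\Delta)U_\a&=e^{-j}\Big(u\,(\partial_t-\Delta)\chi_\a-2\sum_l\partial_l\chi_\a\,\partial_lu\Big).
\end{align*}
The proof for $V_\a$ is the same.
\end{proof}

\begin{lemma}\label{time} Let $U$ be either $U_\a$ or $V_\a$. Then
$$\int_0^\infty\|\nabla U(t)\|_{L^2}^2\,dt+\int_0^\infty\|U(2t)-U(t)\|_{L^2}^2\,\frac{dt}t\le C{\mathcal E}_\a.$$
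\end{lemma}

\begin{proof} The first integral is bounded by Lemma \ref{pieces}. For the second, write
$$U(2t)-U(t)=(e^{t\Delta}-I)U(t)+Z(t),\qquad Z(t)=U(2t)-e^{t\Delta}U(t).$$
Since $(1-e^{-s})^2\le s$ for $s\ge0$, Plancherel's theorem gives
$$\|(e^{t\Delta}-I)U(t)\|_{L^2}^2\le t\|\nabla U(t)\|_{L^2}^2,$$
so this term is controlled by the first integral.

Next, $\|Z(t)\|_{L^\infty}\le2e$. By Duhamel's formula,
$$Z(t)=\int_t^{2t}e^{(2t-s)\Delta}\big((\partial_t-\Delta)U\big)(s)\,ds.$$
Therefore
$$\|Z(t)\|_{L^2}^2\le 2e\|Z(t)\|_{L^1}\le 2e\int_t^{2t}\big\|\big((\partial_t-\Delta)U\big)(s)\big\|_{L^1}\,ds.$$
Integrating against $dt/t$ and applying Lemma \ref{pieces}, we obtain the bound $C{\mathcal E}_\a$.
\end{proof}

Suppose first that $P(\xi)=\sum_{l,l'}A_{ll'}\xi_l\xi_{l'}$ has degree two. For functions $U,V$ on $\R^n$ define
$$q(U,V)=\sum_{l,l'}\int_{\R^n}\langle A_{ll'}\partial_lU,\partial_{l'}V\rangle\,dx=\int_{\R^n}\langle P(\xi)\widehat U,\widehat V\rangle\,d\xi.$$
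The second expression shows that $|q(U,V)|\le\|\nabla U\|_{L^2}\|\nabla V\|_{L^2}$, and that
$$\int_{\R^n}\langle Tf,g\rangle\,dx=2\int_0^\infty q(u(t),v(t))\,dt.$$
Expand the derivatives of $\chi_\a u$ and $\chi_\a v$. By (\ref{part}) the mixed terms cancel, and pointwise
$$\sum_\a\sum_{l,l'}\langle A_{ll'}\partial_l(\chi_\a u),\partial_{l'}(\chi_\a v)\rangle
=\sum_{l,l'}\langle A_{ll'}\partial_lu,\partial_{l'}v\rangle+\sum_\a\langle P(\nabla\chi_\a)u,v\rangle.$$
The sum of the absolute values of all these terms is at most $c(n,P)FG\rho$. Thus for almost every $t$ we may integrate in $x$ term by term. This yields
$$q(u(t),v(t))=\sum_\a\lambda_\a\, q(U_\a(t),V_\a(t))-\sum_\a\int_{\R^n}\langle P(\nabla\chi_\a)u,v\rangle\,dx.$$
The vector $\nabla\chi_\a$ is real, so $\|P(\nabla\chi_\a)\|\le|\nabla\chi_\a|^2$. By Lemmas \ref{pieces} and \ref{time},
$$\int_0^\infty|q(u(t),v(t))|\,dt\le C\sum_\a\lambda_\a{\mathcal E}_\a+C\sum_\a\iint_{\O_\a}FG\rho\,dx\,dt.$$
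In view of (\ref{sum}), this proves (\ref{in1}) in degree two.

Suppose now that $P(\xi)=\sum_lA_l\xi_l$ has degree one. Let $D=\sum_lA_l\partial_l$, and let $D^*$ be its formal adjoint. By Plancherel's theorem,
$$\|DU\|_{L^2}\le\|\nabla U\|_{L^2},\qquad \|D^*V\|_{L^2}\le\|\nabla V\|_{L^2}.$$
Put
$$b(t)=\int_{\R^n}\langle Du(t),v(t)\rangle\,dx=i\int_{\R^n}e^{-2t|\xi|^2}\langle P(\xi)\widehat f,\widehat g\rangle\,d\xi.$$
We have $\int_0^\infty e^{-2t|\xi|^2}t^{-1/2}dt=\sqrt{\pi/2}\,|\xi|^{-1}$. Hence the integral $\int_0^\infty b(t)t^{-1/2}dt$ converges absolutely, and it equals $i\sqrt{\pi/2}\int\langle Tf,g\rangle dx$.
Replacing $b(t)$ by $b(2t)$ multiplies this integral by $2^{-1/2}$. Consequently,
\begin{equation}\label{dil}
\Big|\int_{\R^n}\langle Tf,g\rangle\,dx\Big|\le C\int_0^\infty|b(t)-b(2t)|\,\frac{dt}{\sqrt t}.
\end{equation}

By (\ref{part}), $\sum_\a\langle D(\chi_\a u),\chi_\a v\rangle=\langle Du,v\rangle$ pointwise. The sum of the absolute values of the terms is at most $c(n,P)FG(1+\rho)$, which is
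integrable in $x$ for almost every $t$. For such $t$,
$$b(t)=\sum_\a\lambda_\a b_\a(t),\qquad b_\a(t)=\int_{\R^n}\langle DU_\a(t),V_\a(t)\rangle\,dx.$$
An integration by parts gives
\begin{align*}
b_\a(t)-b_\a(2t)={}&\int_{\R^n}\langle U_\a(t)-U_\a(2t),D^*V_\a(t)\rangle\,dx\\
&+\int_{\R^n}\langle DU_\a(2t),V_\a(t)-V_\a(2t)\rangle\,dx.
\end{align*}
By the Cauchy--Schwarz inequality and Lemma \ref{time},
$$\int_0^\infty|b_\a(t)-b_\a(2t)|\,\frac{dt}{\sqrt t}\le C{\mathcal E}_\a.$$
Together with (\ref{dil}) and (\ref{sum}), this completes the proof of (\ref{in1}).

It remains to prove (\ref{in2}). Fix $t_0>0$, and write $F_s=F(Y_s,t_0-s)$ and $G_s=G(Y_s,t_0-s)$. These are the martingales $|f|_s$ and $|g|_s$ of Section 2.
Let $\tau_0=0$ and
$$\tau_{m+1}=\inf\{s\in[\tau_m,t_0):F_s\ge4F_{\tau_m}\ \text{or}\ G_s\ge4G_{\tau_m}\},$$
with $\inf\emptyset=t_0$. By the maximal inequality for nonnegative martingales, each of the two alternatives has conditional probability at most $1/4$ given ${\mathcal F}_{\tau_m}$.
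So we have a sparse sequence ${\mathcal S}$. In particular, almost surely $\tau_m=t_0$ for all large $m$.

\begin{lemma}\label{local} On the event $\{\tau_m<t_0\}$,
$$\E_x\Big(\int_{\tau_m}^{\tau_{m+1}}\frac{|\nabla u|^2+|\nabla F|^2}{F}(Y_s,t_0-s)\,ds\,\Big|\,{\mathcal F}_{\tau_m}\Big)\le 9F_{\tau_m}.$$
The same holds with $v,G$ in place of $u,F$.
\end{lemma}

\begin{proof} Condition on ${\mathcal F}_{\tau_m}$, put $a=F_{\tau_m}$, and consider
$$\Psi=\frac{|u|^2}F+3F\log\frac F{4a}.$$
Since $u$ and $F$ solve the heat equation, and $|u|\le F$,
$$(\Delta-\partial_t)\Psi=\frac2F\sum_l\Big|\partial_lu-\frac uF\partial_lF\Big|^2+\frac{3|\nabla F|^2}F\ge\frac{|\nabla u|^2+|\nabla F|^2}{F}.$$
For $\tau_m\le s<\tau_{m+1}$ we have $F_s\le4a$. Hence $\Psi(Y_s,t_0-s)$ stays in the interval $[-12a/e,\,4a]$, whose length is less than $9a$.
By It\^o's formula, the process
$$\Psi(Y_s,t_0-s)-\int_{\tau_m}^s\big((\Delta-\partial_t)\Psi\big)(Y_r,t_0-r)\,dr$$
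is a local martingale on $[\tau_m,t_0)$. Stopping it at $\tau_{m+1}$ and along a localizing sequence, and using monotone convergence, we obtain the lemma.
\end{proof}

For $\tau_m\le s<\tau_{m+1}$ we have $F_s\le4F_{\tau_m}$ and $G_s\le4G_{\tau_m}$. Also
$$FG\rho=G\,\frac{|\nabla u|^2+|\nabla F|^2}{F}+F\,\frac{|\nabla v|^2+|\nabla G|^2}{G}.$$
Therefore (\ref{inv}), Lemma \ref{local} and (\ref{form}) give
\begin{align*}
\int_0^{t_0}\!\!\int_{\R^n}FG\rho\,dx\,dt&=\E\sum_m\int_{\tau_m}^{\tau_{m+1}}(FG\rho)(Y_s,t_0-s)\,ds\\
&\le72\,\E\sum_m{\bf 1}_{\{\tau_m<t_0\}}F_{\tau_m}G_{\tau_m}=72\int_{\R^n}(\AS|f|)\,|g|\,dx.
\end{align*}
Letting $t_0\to\infty$ proves (\ref{in2}), and with it (\ref{dom}).

Bounded compactly supported functions are dense in $L^p(w)$ and in its dual $L^{p'}(\s)$. Hence (\ref{dom}) and Proposition \ref{sparse} imply (\ref{lin}).
They also imply Theorem \ref{unweighted}, because $pp'\le4(p^*-1)$.

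\begin{remark}\label{three} Theorem \ref{unweighted}, and therefore (\ref{dom}), fails for symbols of degree three. For $n\ge2$, let the components of $P$ be an orthonormal basis of the
spherical harmonics of degree three, multiplied by a common constant so that $|P|=1$ on the unit sphere. Then $\|T\|_{L^2}=1$. By \cite[Ch.~III, \S3]{St1}, the kernel of $T$ has modulus $\kappa_n|x|^{-n}$, where
$$\kappa_n=\pi^{-n/2}\,\Gamma\big(\tfrac{n+3}2\big)\big/\Gamma\big(\tfrac32\big).$$
For $f={\bf 1}_{B_1}/|B_1|$ we thus have $|x|^n|Tf(x)|\to\kappa_n$ as $|x|\to\infty$. It follows that
$$\liminf_{p\to1}\,(p-1)\|T\|_{L^p}\ge\kappa_n|B_1|\ge c\sqrt n.$$
\end{remark}

\section{Proof of (\ref{comp})}

A ball in $\R^n$ is concentrated in a shell of relative width $1/n$, whereas $\gamma$ is spread over a shell of relative width $1/\sqrt n$.
For this reason a direct comparison of the two depends on $n$. The measure $\beta_r*\beta_r$, however, is spread over a width of the same order as $\gamma$, and it is controlled by Proposition \ref{conv}.

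Let $Q=\|w\|_{A_p}$, and let $h$ be the least integer with $h\ge\sqrt{\log(2Q)}$. Then $h\ge1$, $Q\le e^{h^2}$ and $h^2\le4\log(2Q)$.
By Section 2.2, it suffices to show that
\begin{equation}\label{goal}
[w]_\gamma\le e^{C_ph^2}.
\end{equation}
Let $\d_p>0$ be a small constant, to be chosen below. If $h>\d_p\sqrt n$, then (\ref{goal}) follows from Proposition \ref{crude}. We therefore assume that $h\le\d_p\sqrt n$.
In particular $n\ge\d_p^{-2}$ is large.

For $k\in{\mathbb Z}$, let $\nu_k$ be the rotation invariant probability measure under which $s=\log|y|^2$ is uniformly distributed on $[k/\sqrt n,(k+1)/\sqrt n)$.

\begin{lemma}\label{shells} We have
\begin{equation}\label{upper}
\gamma\le C\sum_{k\in{\mathbb Z}}e^{-c\min(k^2,\,|k|\sqrt n)}\,\nu_k.
\end{equation}
Further, there is an absolute constant $\d>0$ with the following property. If $1\le h\le\d\sqrt n$, $|l-k|\le h$ and $2r^2=e^{k/\sqrt n}$, then
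\begin{equation}\label{lower}
\nu_l\le e^{Ch^2}\,\beta_r*\beta_r.
\end{equation}
\end{lemma}

\begin{proof} All the measures are rotation invariant, so it is enough to compare the densities of $s=\log|y|^2$. Under $\nu_k$ this density equals $\sqrt n$ on its interval.
Under $\gamma$ it is
$$\frac{(n/2)^{n/2}}{\Gamma(n/2)}\,e^{\frac n2(s-e^s)}\le\sqrt n\,e^{-\frac n2(e^s-1-s)},$$
by Stirling's formula. Since $e^s-1-s\ge c\min(s^2,|s|)$, we obtain (\ref{upper}).

In (\ref{lower}) we may assume, by a dilation, that $k=0$ and $r^2=1/2$. Let $y_1,y_2$ be independent and uniformly distributed in $B_r$, and put $a_j=|y_j|^2$.
With probability at least $(1-e^{-1/2})^2$, both $a_1$ and $a_2$ lie in $[\frac12-\frac1{2n},\frac12]$. Condition on such values. Then
$$e^s=|y_1+y_2|^2=a_1+a_2+2\sqrt{a_1a_2}\,\theta,$$
where $\theta$ has the density $c_n(1-\theta^2)^{(n-3)/2}$ on $[-1,1]$, with $c_n\ge c\sqrt n$.

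On the support of $\nu_l$ we have $|s|\le 2h/\sqrt n$. If $\d$ is small, the corresponding $\theta$ satisfies
$$|\theta|\le C(|s|+1/n)\le Ch/\sqrt n\le1/2,\qquad d\theta/ds\ge c.$$
Hence the density of $s$ at such points is at least $c\sqrt n\,e^{-n\theta^2}\ge\sqrt n\,e^{-Ch^2}$. This is (\ref{lower}).
\end{proof}

Take $\d_p\le\d$, and set
$$W_k=\int w\,d\nu_k,\qquad\Sigma_k=\int\s\,d\nu_k.$$
If $|k-l|\le h$, then (\ref{lower}) applies to both $\nu_k$ and $\nu_l$ with the same $r$. By Proposition \ref{conv},
\begin{equation}\label{near}
W_k\Sigma_l^{p-1}\le e^{Cph^2}Q^2\le e^{(Cp+2)h^2}.
\end{equation}
On the other hand, $W_k\Sigma_k^{p-1}\ge1$ and $W_l\Sigma_l^{p-1}\ge1$. Comparing these inequalities with (\ref{near}), we find a constant $L$, depending only on $p$, such that
$$W_k\le e^{Lh^2}W_l\qquad\text{and}\qquad\Sigma_l\le e^{Lh^2}\Sigma_k\qquad(|k-l|\le h).$$
One can pass from $0$ to $k$ in at most $|k|/h+1$ steps of length at most $h$. Thus, for all $k$,
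$$W_k\le e^{Lh(|k|+h)}W_0,\qquad\Sigma_k\le e^{Lh(|k|+h)}\Sigma_0.$$

Now choose $\d_p$ so that also $L\d_p\le c/2$, where $c$ is the constant in (\ref{upper}). Then $Lh\le c\sqrt n/2$, and
$$\sum_ke^{-c\min(k^2,\,|k|\sqrt n)+Lh|k|}\le\sum_ke^{-ck^2+Lh|k|}+\sum_ke^{-c|k|/2}\le Ce^{L^2h^2/c}.$$
By (\ref{upper}), it follows that
$$\int w\,d\gamma\le e^{C_ph^2}W_0\qquad\text{and}\qquad\int\s\,d\gamma\le e^{C_ph^2}\Sigma_0.$$
Combining this with (\ref{near}) for $k=l=0$ gives (\ref{goal}). Theorem \ref{weighted} is proved.

\end{document}
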